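\documentclass[12pt]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate,1]{label={\upshape(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{refined}{Theorem E$'$}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator*{\E}{\mathbb{E}}

\begin{document}

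\title{M\"obius disjointness in short intervals of $\F_q[t]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Sarnak's M\"obius disjointness conjecture in short intervals of
$\F_q[t]$, for every fixed finite field of characteristic $p\geqslant5$. The
M\"obius function is orthogonal to every sequence of zero entropy on every
interval of at least $q^{\theta n}$ polynomials of degree $n$, provided that
$\theta>p/(2p-4)$. As $p$ grows, this exponent tends to the value $1/2$ that the
Riemann hypothesis gives for the constant sequence. On the same intervals we
bound the Gowers norms of all orders with a power saving. Both results come from
approximating the M\"obius function by an average of bounded functions, each of
which satisfies a strong form of Chowla's conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the \emph{M\"obius function} $\mu$ of the ring $A=\F_q[t]$.
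For a monic polynomial $f$, the value $\mu(f)$ is $(-1)^k$ if $f$ is a product
of $k$ distinct primes, and is zero otherwise. An \emph{interval} is the set of
monic polynomials of degree $n$ in which all but the lowest $m$ coefficients
have been prescribed. It is \emph{short} if $m/n$ is bounded away from $1$. A
bounded function on $A$ is \emph{deterministic} if it has zero entropy under
translation, which is to say that it displays only subexponentially many local
patterns. Sarnak~\cite{Sarnak} conjectured that the M\"obius function of the
integers is orthogonal to every deterministic sequence. We consider the same
assertion for $A$, with $q$ fixed and $n\to\infty$, and we ask that it hold on
each individual short interval.

The simplest deterministic sequence is the constant one. For it, Weil's Riemann
hypothesis gives cancellation as soon as $m\geqslant(\frac12+\varepsilon)n$.
Shorter intervals have been treated for large fields, by Sawin and
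Shusterman~\cite{SS} and by Sawin~\cite{Sawin}. Earlier work goes beyond the
constant sequence along two routes.
\begin{itemize}
\item One may treat particular families of sequences. On the full interval
$m=n$, additive characters were handled by Porritt~\cite{Porritt} and by
Bienvenu and L\^e~\cite{BL}, following Hayes~\cite{Hayes3}. The paper~\cite{BL}
also treats quadratic phases, and Mili\'cevi\'c and Randelovi\'c~\cite{MR} treat
polynomial phases of higher degree. Over the integers, Matom\"aki, Shao, Tao and
Ter\"av\"ainen~\cite{MSTT} proved orthogonality to nilsequences on all intervals
of length $X^{5/8+\varepsilon}$.

\item One may study the correlations $\mu(f+h_1)\cdots\mu(f+h_k)$.
\emph{Chowla's conjecture} says that they have mean zero for distinct shifts,
and its truth for all $k$ implies Sarnak's conjecture~\cite{Sarnak,AKLR}. Carmon
and Rudnick~\cite{CR} proved it in the limit $q\to\infty$. Klurman, Mangerel and
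Ter\"av\"ainen~\cite{KMT} proved the case $k=2$ for fixed $q$, on average over
the degree. Sawin and Shusterman~\cite{SS} proved it in odd characteristic $p$
when $q>p^2k^2e^2$, and in short intervals under a stronger condition of the
same kind.
\end{itemize}
The first route depends on the algebraic form of the sequence. The second needs
correlations of every order, while the theorem of~\cite{SS} gives boundedly many
orders over any one field. So these results do not yield Sarnak's conjecture for
any value of $q$.

In Theorem~\ref{thm:sarnak} we prove the conjecture on every interval with
$m\geqslant\theta n$, where $\theta>p/(2p-4)$, over every finite field of
characteristic $p\geqslant5$. Thus any $\theta>5/6$ is allowed over $\F_5$, and
any $\theta>7/10$ over $\F_7$.

We use an observation of Sawin and Shusterman~\cite{SS}, which refines one of
Conrad, Conrad and Gross~\cite{CCG}. On a \emph{line} $\{f+\delta s^p\}$, where
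$s$ varies, the M\"obius function is a quadratic character whose modulus is the
Wronskian $f'\delta-f\delta'$. The line is very short compared with this
modulus, and that is why~\cite{SS} needs a large field. If the modulus happens
to be \emph{smooth}, meaning that all its prime factors are small, then the
length is no obstacle. The $q$-analogue of van der Corput's method, due to
Heath-Brown~\cite{HB} and to Graham and Ringrose~\cite{GR}, then gives
cancellation in correlations of any order. Restricting to factorable moduli is a
familiar way to prove lower bounds; see~\cite{HBcubic}.

There are two apparent objections to using it for cancellation. The first is
that most lines in a given direction $\delta$ do not have a smooth modulus. We
answer this by varying $\delta$, and we show that the smooth lines in all
directions together cover the interval almost evenly. The second is that a
correlation of order $k$ involves $k$ moduli, and we do not show that they can
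be smooth simultaneously. But Sarnak's conjecture is a statement about a
seminorm of $\mu$, and so the triangle inequality applies. It lets us replace
$\mu$ by its restriction to the smooth lines of one direction \emph{before} any
correlation is formed. After that, every modulus that occurs is smooth.

\section{Statement of results}\label{sec:results}

Throughout, $q$ is a power of a prime $p\geqslant5$, and $\theta$ is a real
number with
\begin{equation}\label{eq:theta}
  \frac{p}{2p-4}<\theta\leqslant1 .
\end{equation}
All constants may depend on $q$ and $\theta$; other dependence is indicated by
subscripts. We write $|f|=q^{\deg f}$, and we let $V_m$ be the group of
polynomials of degree less than $m$. A \emph{prime} is a monic irreducible
polynomial. A \emph{$\theta$-interval of degree $n$} is a set
\[
  I=f_0+V_m,\qquad f_0\text{ monic of degree }n,\qquad
  \theta n\leqslant m\leqslant n .
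\]
The symbol $\E$ denotes the average over a finite set.

\subsection{Results for deterministic sequences}

Let $a\colon A\to\C$ be bounded. Its \emph{patterns} on a finite set $V\subset A$
are the functions $h\mapsto a(f+h)$ on $V$, for $f\in A$. We call $a$
\emph{deterministic} if, for each $\varepsilon>0$, its patterns on $V_L$ can be
covered by $\exp(o(q^L))$ balls of radius $\varepsilon$ in the supremum norm, as
$L\to\infty$. For example, suppose that the additive group $A$ acts on a compact
metric space with zero topological entropy. Then $a(f)=F(f\cdot x)$ is
deterministic for every point $x$ and every continuous function $F$.

\begin{maintheorem}\label{thm:sarnak}
Let $a\colon A\to\C$ be deterministic. Then
\[
  \lim_{n\to\infty}\ \sup_I\ \Bigl|\E_{f\in I}\mu(f)a(f)\Bigr|=0,
\]
where the supremum is over all $\theta$-intervals of degree $n$.
\end{maintheorem}

This follows from a quantitative statement, in which the pattern is allowed to
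depend on $f$ in an arbitrary way.

\begin{maintheorem}\label{thm:patterns}
There is a constant $C$, and for each integer $k\geqslant1$ a constant $c_k>0$,
with the following property. Let $I=f_0+V_m$ be a $\theta$-interval of degree
$n$, let $V$ be a nonempty subset of $V_m$, and let $\cA$ be a nonempty finite
set of functions $V\to\C$ bounded by $1$. Then
\begin{equation}\label{eq:patterns}
  \E_{f\in I}\ \max_{a\in\cA}\ \Bigl|\E_{h\in V}\mu(f+h)a(h)\Bigr|
  \leqslant|\cA|^{1/2k}\Bigl(C\sqrt{k/|V|}+O_k(q^{-c_kn})\Bigr).
\end{equation}
\end{maintheorem}

\subsection{Applications to complexity and Gowers norms}

Theorem~\ref{thm:patterns} gives a power saving against sequences of polynomial
complexity. It also shows that $\mu$ has positive entropy within every
$\theta$-interval.

\begin{maincorollary}\label{cor:complexity}
Let $I$ be a $\theta$-interval of degree $n$.
\begin{enumerate}
\item Suppose that $a\colon A\to\C$ is bounded and has $O(q^{\kappa L})$
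patterns on $V_L$, for some $\kappa\geqslant1$ and all $L$. Then
$\E_{f\in I}\mu(f)a(f)\ll_a q^{-cn}$ for some $c=c(\kappa)>0$.
\item There is a constant $c>0$ such that, for every nonempty finite set
$V\subset A$ and all $n$ sufficiently large in terms of $V$, the vectors
$(\mu(f+h))_{h\in V}$ with $f\in I$ take at least $\exp(c|V|-1)$ distinct values.
\end{enumerate}
\end{maincorollary}

For a subgroup $V\subseteq V_m$ and a real function $F$ on $I$, define the
\emph{local Gowers norm} by
\[
  \|F\|_{U^k(I;V)}^{2^k}
  =\E_{f\in I}\ \E_{\mathbf h\in V^k}\ \prod_{\omega\in\{0,1\}^k}
  F(f+\omega\cdot\mathbf h).
\]
For $V=V_m$ this is the Gowers norm of $F$ on the interval $I$. For $V=V_L$ it
measures uniformity on almost all subintervals of $I$ of length $q^L$, as
in~\cite{MRTTZ}.

\begin{maintheorem}\label{thm:gowers}
For each $k\geqslant1$ there is $c_k>0$ such that, for every $\theta$-interval
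$I=f_0+V_m$ of degree $n$ and every subgroup $V\subseteq V_m$,
\[
  \|\mu\|_{U^k(I;V)}\ll_k|V|^{-1/2^k}+q^{-c_kn}.
\]
\end{maintheorem}

\subsection{A decomposition of the M\"obius function}

The results above are deduced in Section~\ref{sec:applications} from the
following theorem.

\begin{maintheorem}\label{thm:decomposition}
There are positive constants $C_0,b,b_1,b_2,\ldots$ such that every
$\theta$-interval $I=f_0+V_m$ of sufficiently large degree $n$ carries a finite
family of weights $w_\delta\colon I\to[0,C_0]$ with the following properties.
\begin{enumerate}
\item The weights average to $1$, in the sense that
\[
  \E_{f\in I}\ \Bigl|1-\E_\delta w_\delta(f)\Bigr|^2\ll q^{-bn}.
\]
\item For each $\delta$ and each $j\geqslant1$, and for all
$h_1,\ldots,h_j\in V_m$ with $h_1\notin\{h_2,\ldots,h_j\}$,
\[
  \E_{f\in I}\ \prod_{i=1}^j(\mu w_\delta)(f+h_i)\ll_j q^{-b_jn}.
\]
\end{enumerate}
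\end{maintheorem}

The weights are constructed in Section~\ref{sec:family}, where the theorem is
refined to Theorem~E$'$ and property (ii) is proved. Property (i) is proved in
Section~\ref{sec:directions}. It rests on an equidistribution result in
Section~\ref{sec:smooth}, which is the source of the condition~\eqref{eq:theta}.

\begin{remark}
We do not prove Chowla's conjecture for $\mu$ itself in short intervals.
Inserting (i) in a correlation of $\mu$ produces weights with different indices
$\delta$, to which (ii) does not apply. We also obtain nothing in
characteristics $2$ and $3$, or in the range $1/2<\theta\leqslant p/(2p-4)$.
\end{remark}

\section{The family of weights}\label{sec:family}

In this section we define the weights and estimate the correlations of
$\mu w_\delta$. We begin by fixing parameters. By~\eqref{eq:theta}, the number
$\eta=\theta(\frac12-\frac1p)-\frac14$ is positive. Fix an integer $r$ with
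\[
  r\geqslant10p\qquad\text{and}\qquad r^2\geqslant8/\eta .
\]
Let $I=f_0+V_m$ be a $\theta$-interval of degree $n$. Then $m>n/2$ and
\begin{equation}\label{eq:eta}
  \frac{2m-n}{4}-\frac mp\geqslant\eta n .
\end{equation}
Let $d$ be the least integer with $d\geqslant n/(32pr^2)$ and
$d\not\equiv n\bmod p$, and put
\[
  N=n+d-1,\qquad M=m+d-1,\qquad
  \ell=\Bigl\lfloor\frac{m-d}{p}\Bigr\rfloor,\qquad m'=m-(p+2)d .
\]
Until the end of Section~\ref{sec:directions} we assume that $n$ is large. In
particular $m'>0$, and
\begin{equation}\label{eq:sizes}
  n\leqslant N\leqslant\frac{3n}2,\qquad p\leqslant d<\frac N{2r},\qquad
  \frac{2N}{r}\leqslant\ell .
\end{equation}

\subsection{Lines and their moduli}

Let $\cD$ be the set of monic polynomials of degree $d$. We call its elements
\emph{directions}. For $\delta\in\cD$ define a subgroup of $V_m$ and an
$\F_q$-linear map on $A$ by
\[
  H_\delta=\{\delta s^p:s\in V_\ell\},\qquad
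  X_\delta(f)=\frac{f'\delta-f\delta'}{n-d}.
\]
If $f$ is monic of degree $n$, then $X_\delta(f)$ is monic of degree $N$.
Moreover $X_\delta(V_m)\subseteq V_M$, and $X_\delta(u^pf)=u^pX_\delta(f)$ for
all $u\in A$. Since $X_\delta(\delta)=0$, the map $X_\delta$ vanishes on
$H_\delta$. We call a coset $f+H_\delta\subseteq I$ a \emph{line} in the
direction $\delta$, and we call $X_\delta(f)$ its \emph{modulus}.

The next lemma is the observation of~\cite{SS} mentioned in the introduction. We
include a proof, since we need to allow $f$ and $\delta$ to have a common
factor. The Jacobi symbol of $A$ is denoted $\leg{\cdot}{\cdot}$.

\begin{lemma}\label{lem:line}
Let $f\in I$ and $\delta\in\cD$, and let $g$ be their monic greatest common
divisor. There is $\epsilon\in\{0,\pm1\}$ such that
\[
  \mu(f+\delta s^p)=\epsilon\leg{(f+\delta s^p)/g}{X_\delta(f)}
  \qquad\text{for all }s\in V_\ell .
\]
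\end{lemma}

\begin{proof}
Write $f=gf_1$ and $\delta=g\delta_1$. Then $F=f_1+\delta_1s^p$ is monic and
prime to $\delta_1$, and its degree does not depend on $s$. We have
\[
  F'\delta_1-F\delta_1'=f_1'\delta_1-f_1\delta_1'=(n-d)x,
\]
where $x=X_\delta(f)/g^2$ is a monic polynomial. In the rest of the proof, $\pm$
denotes a sign that does not depend on $s$.

Pellet's formula says that $\mu(F)$ is $(-1)^{\deg F}$ times the quadratic
character of the discriminant of $F$; see~\cite{CCG}. Equivalently
$\mu(F)=\pm\leg{F'}{F}$. Since $F'\delta_1\equiv(n-d)x\bmod F$, quadratic
reciprocity~\cite[Chapter 3]{Rosen} gives
\[
  \mu(F)=\pm\leg{x}{F}\leg{\delta_1}{F}
  =\pm\leg{F}{x}\leg{f_1}{\delta_1}=\pm\leg Fx .
\]
Finally $\mu(gF)=\mu(g)\mu(F)\leg{F}{g^2}$, because the last symbol is the
indicator of $\gcd(F,g)=1$.
\end{proof}

\subsection{Smooth moduli}

For $1\leqslant i\leqslant r$, let $\mathcal P_i$ be the set of primes $P$ with
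\[
  \frac Nr-\frac{(i+1)N}{r^4}<\deg P\leqslant\frac Nr-\frac{iN}{r^4}.
\]
These sets are disjoint. Let $\cS$ be the set of monic polynomials of degree $N$
of the form
\begin{equation}\label{eq:factorization}
  x=vP_1\cdots P_r,\qquad P_i\in\mathcal P_i .
\end{equation}
In such a factorization we have
\begin{equation}\label{eq:degrees}
  \frac{N}{2r^2}\leqslant\deg v\leqslant\frac N{r^2}<\frac N{2r}<\deg P_i
  \leqslant\frac Nr .
\end{equation}
Hence the factorization is unique, and each $P_i$ divides $x$ exactly once. By
the prime polynomial theorem, the density
\[
  \sigma:=\frac{|\cS|}{q^N}=\prod_{i=1}^r\ \sum_{P\in\mathcal P_i}\frac1{|P|}
\]
tends to $\prod_i\log\frac{r^3-i}{r^3-i-1}>0$ as $n\to\infty$. Thus
$\sigma^{-1}$ is bounded by a constant $C_0$.

\begin{refined}[Refinement of Theorem~\ref{thm:decomposition}]
Properties {\upshape(i)} and {\upshape(ii)} of Theorem~\ref{thm:decomposition}
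hold for the weights
\[
  w_\delta(f)=\sigma^{-1}\mathbf 1_{\cS}(X_\delta(f)),\qquad\delta\in\cD .
\]
\end{refined}

Note that $w_\delta$ is constant on each line in the direction $\delta$.

\subsection{Correlations along smooth lines}

We use the $q$-analogue of van der Corput's method in the following form.

\begin{lemma}\label{lem:vdc}
Let $K_1,\ldots,K_B$ be subgroups of a finite abelian group $G$, with
$B\geqslant1$. Let $\Phi_0,\ldots,\Phi_B\colon G\to[-1,1]$, and suppose that
$\Phi_i$ is invariant under $K_i$ for $1\leqslant i\leqslant B$. Then
\[
  \Bigl|\E_{s\in G}\prod_{i=0}^B\Phi_i(s)\Bigr|^{2^B}\leqslant
  \E_{s\in G}\ \E_{\mathbf k\in K_1\times\cdots\times K_B}\
  \prod_{\omega\in\{0,1\}^B}\Phi_0(s+\omega\cdot\mathbf k).
\]
\end{lemma}

\begin{proof}
Average first over each coset of $K_B$, on which $\Phi_B$ is constant. The
Cauchy--Schwarz inequality gives
\[
  \Bigl|\E_s\prod_{i=0}^B\Phi_i(s)\Bigr|^2\leqslant
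  \E_{k\in K_B}\ \E_s\ \prod_{i=0}^{B-1}\Phi_i(s)\Phi_i(s+k).
\]
For $B=1$ this is the assertion. For $B>1$, raise it to the power $2^{B-1}$, use
H\"older's inequality in $k$, and apply the case $B-1$ to the functions
$\Phi_i(s)\Phi_i(s+k)$.
\end{proof}

We also need Weil's bound~\cite[Theorem 5.41]{LN}. If $P$ is a prime and $R$ is
a monic polynomial over the field $A/P$ that is not a square, then
\begin{equation}\label{eq:weil}
  \Bigl|\E_{y\in A/P}\leg{R(y)}{P}\Bigr|\leqslant(\deg R)\,|P|^{-1/2}.
\end{equation}
We apply it to a cube average, as is done for Gowers norms of characters
in~\cite{FKM}.

\begin{proof}[\textbf{Proof of Theorem~E$'$, property (ii)}]
Let $\mathcal B$ be the set of primes in $\mathcal P_1$ that divide one of the
nonzero polynomials $h_i-h_1$ with $i\geqslant2$. By~\eqref{eq:degrees} we have
$|\mathcal B|\leqslant2rj$. A prime $P\in\mathcal P_1$ does not divide $\delta$,
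by~\eqref{eq:sizes}, and
\[
  (n-d)X_\delta(Pg)\equiv\delta P'g\bmod P\qquad(g\in A).
\]
As $PV_{\deg P}\subseteq V_m$, it follows that $X_\delta$ maps $V_m$ onto $A/P$.
So the proportion of $f\in I$ for which $X_\delta(f+h_1)$ has a prime factor in
$\mathcal B$ is $O_j(q^{-N/2r})$. These $f$ form a union of lines in the
direction $\delta$, and we discard them.

Consider one of the remaining lines $f+H_\delta$, and put $x_i=X_\delta(f+h_i)$.
The product in (ii) vanishes on this line unless every $x_i$ lies in $\cS$. In
that case its average over the line is $\sigma^{-j}Y$, where
\[
  Y=\E_{s\in V_\ell}\ \prod_{i=1}^j\mu(f+h_i+\delta s^p).
\]
Let $P$ be the prime of $\mathcal P_1$ that divides $x_1$, so that
$P\notin\mathcal B$. Let $T=\{i:P\mid x_i\}$.

Apply Lemma~\ref{lem:line} to each factor in $Y$, and split each Jacobi symbol
according to the factorization~\eqref{eq:factorization} of $x_i$. Since
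$P\nmid\delta$, the symbols with denominator $P$ multiply, up to a constant
sign, to
\[
  \Phi_0(s)=\prod_{i\in T}\leg{f+h_i+\delta s^p}{P}.
\]
Call the other symbols $\Phi_1,\ldots,\Phi_B$, where
$1\leqslant B\leqslant j(r+1)$. As a function of $s$, each $\Phi_i$ is periodic
modulo its denominator $D_i$. This denominator is prime to $P$ and has degree at
most $N/r$. By~\eqref{eq:sizes}, the group $K_i=D_iV_{\deg P}$ lies in $V_\ell$,
and it maps bijectively to $A/P$.

The map $s\mapsto\delta s^p$ is an additive bijection of $A/P$. Hence
Lemma~\ref{lem:vdc} gives
\[
  |Y|^{2^B}\leqslant
  \E_{\mathbf z\in(A/P)^B}\ \E_{y\in A/P}\leg{R_{\mathbf z}(y)}{P},\qquad
  R_{\mathbf z}(y)=\prod_{i\in T}\ \prod_{\omega\in\{0,1\}^B}
  (y+h_i+\omega\cdot\mathbf z).
\]
The root $-h_1$ of $R_{\mathbf z}$ is simple unless
$h_i-h_1+\omega\cdot\mathbf z\equiv0\bmod P$ for some $(i,\omega)\neq(1,0)$.
This cannot happen with $\omega=0$, because $P\notin\mathcal B$. For given $i$
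and $\omega\neq0$, it happens for a proportion $|P|^{-1}$ of all $\mathbf z$.
For every other $\mathbf z$ we may use~\eqref{eq:weil}. Therefore
\[
  |Y|^{2^B}\ll_j|P|^{-1/2}\leqslant q^{-n/4r}.
\]
This proves (ii) with $b_j=2^{-j(r+1)}/(4r)$.
\end{proof}

\section{Smooth polynomials in subspaces}\label{sec:smooth}

The moduli of the lines in a fixed direction form an affine subspace of a short
interval, and its codimension in that interval is about $m/p$. In this section
we show that $\cS$ has its expected density on such subspaces.

\subsection{Exponential sums over a short interval}

Extend $|\cdot|$ to the field $\F_q((1/t))$, and define a character of this
field by
\[
  \ee\Bigl(\sum a_it^i\Bigr)
  =\exp\bigl(2\pi i\operatorname{Tr}_{\F_q/\F_p}(a_{-1})/p\bigr).
\]
Every additive character of $V_M$ has the form $y\mapsto\ee(\xi y)$. For
$i\geqslant0$ let
\[
  \Gamma_i=\{1+y:y\in\F_q((1/t)),\ |y|<q^{-i}\}.
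\]
This is a multiplicative subgroup of index $q^i$ in $\Gamma_0$. For a monic
polynomial $x$, put $\langle x\rangle=xt^{-\deg x}\in\Gamma_0$.

Let $Q$ be monic of degree at most $N$, and put
$G_Q=(A/Q)^\times\times\Gamma_0/\Gamma_N$. The map
$x\mapsto(x\bmod Q,\langle x\rangle)$ sends monic polynomials prime to $Q$
multiplicatively to $G_Q$. We use Weil's Riemann hypothesis for the characters
of Hayes in the following form; see~\cite{Hayes,Rhin}. For every nontrivial
character $\chi$ of $G_Q$ and every $i\geqslant1$,
\begin{equation}\label{eq:RH}
  \sum_{\substack{\deg P=i\\P\nmid Q}}\chi(P)\ll Nq^{i/2}.
\end{equation}
The next lemma adapts the method of~\cite{Hayes3,BL,Porritt} to the set $\cS$
and to short intervals. Put
\[
  \mathcal E=q^{-(2M-N)/4+2N/r^2}.
\]

\begin{lemma}\label{lem:expsum}
Let $x_0$ be monic of degree $N$. For an additive character $\psi$ of $V_M$,
write
\[
  S(\psi)=\E_{y\in V_M}\mathbf 1_{\cS}(x_0+y)\psi(y).
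\]
Then $S(1)=\sigma+O(\mathcal E)$. If $\psi\neq1$, then one of the following
holds.
\begin{enumerate}
\item $S(\psi)\ll\mathcal E$.
\item There is a reduced fraction $a/Q$ with $\deg Q>N/2r^2$ such that
$\psi(y)=\ee(ay/Q)$ on $V_M$, and $S(\psi)\ll\mathcal E+|Q|^{-9/10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\psi(y)=\ee(\xi y)$, and let $z=\lfloor(2M-N)/2\rfloor$. By Dirichlet's
approximation theorem,
\[
  \xi=\frac aQ+\beta,\qquad\gcd(a,Q)=1,\qquad\deg Q\leqslant z,\qquad
  |\beta|<q^{-z}|Q|^{-1},
\]
with $Q$ monic. For $\psi=1$ we take $\xi=a=\beta=0$ and $Q=1$.

Let $\nu=N-M$, and define a function on $\Gamma_0/\Gamma_N$ by
\[
  \phi(g)=\mathbf 1_{\langle x_0\rangle\Gamma_\nu}(g)\,\ee(\beta t^Ng).
\]
A monic polynomial $x$ of degree $N$ lies in $x_0+V_M$ exactly when
$\langle x\rangle\in\langle x_0\rangle\Gamma_\nu$. Hence
\begin{equation}\label{eq:S}
  S(\psi)=\ee(-\xi x_0)\,q^{-M}\sum_{x\in\cS}\phi(\langle x\rangle)\,\ee(ax/Q).
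\end{equation}

For a function $F$ on a finite abelian group, let $\|F\|_{\mathrm W}$ be the sum
of the absolute values of the coefficients in its expansion in characters. We
first bound $\|\phi\|_{\mathrm W}$. Put $\lambda=\max(\nu,M-z-\deg Q)$, and
define $\vartheta(1+y)=\ee(\beta x_0y)$ on $\Gamma_\nu$. If $|y|<q^{-\nu}$ and
$|y_1|<q^{-\lambda}$, then $|\beta x_0yy_1|\leqslant q^{-3}$. Therefore
\[
  \vartheta(gg_1)=\vartheta(g)\vartheta(g_1)\qquad
  (g\in\Gamma_\nu,\ g_1\in\Gamma_\lambda).
\]
It follows that $\vartheta$ is a combination of the $q^{\lambda-\nu}$ characters
of $\Gamma_\nu$ that agree with it on $\Gamma_\lambda$. By Parseval's identity
and the Cauchy--Schwarz inequality,
$\|\vartheta\|_{\mathrm W}\leqslant q^{(\lambda-\nu)/2}$. This norm is unchanged
by translation, and by extension by zero from a subgroup. Since
$2M-N\leqslant2z+1$, we obtain
\[
  \|\phi\|_{\mathrm W}\leqslant q^{(z+1-\deg Q)/2}.
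\]
Any function on $(A/Q)^\times$ bounded by $1$ has norm at most $|Q|^{1/2}$,
again by Parseval's identity. So for each monic $u$, the function
\[
  F_u(g_1,g_2)=\ee(aug_1/Q)\,\phi(\langle u\rangle g_2)
\]
on $G_Q$ satisfies $\|F_u\|_{\mathrm W}\leqslant q^{(z+1)/2}$. Its mean value
is $\overline\phi\,\gamma_Q(u)$, where
\[
  \overline\phi=
  \begin{cases}
    q^{-\nu}\ee(\beta x_0)&\text{if }|\beta|<q^{-M},\\
    0&\text{otherwise,}
  \end{cases}
  \qquad\qquad
  \gamma_Q(u)=\E_{g\in(A/Q)^\times}\ee(ug/Q).
\]

Now write $x=vP_1\cdots P_r$ in~\eqref{eq:S}. Fix $v$, the degrees of all the
$P_i$, and those $P_i$ that divide $Q$. By~\eqref{eq:degrees} there are
$O(N^rq^{N/r^2})$ ways to do this. Let $u$ be the product of $v$ and the fixed
primes, and write $x=uy$. The summand in~\eqref{eq:S} is $F_u(y)$, and $y$ is a
product of independent primes of prescribed degrees not dividing $Q$. Expand
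$F_u$ in characters. By~\eqref{eq:RH}, the sum over $y$ of each nontrivial
character is $O(N^rq^{N/2})$. The nontrivial characters therefore contribute
\[
  \ll N^{2r}q^{N/r^2+N/2+z/2-M}\ll\mathcal E
\]
to $S(\psi)$. Since $\gamma_Q(u)=\gamma_Q(x)$, we arrive at
\begin{equation}\label{eq:main}
  S(\psi)=\ee(-\xi x_0)\,q^{\nu}\overline\phi\cdot
  q^{-N}\sum_{x\in\cS}\gamma_Q(x)+O(\mathcal E).
\end{equation}

For $\psi=1$ the main term is $\sigma$. Let $\psi\neq1$. We may assume that
$|\beta|<q^{-M}$, since otherwise (i) holds. Then $\psi(y)=\ee(ay/Q)$ on $V_M$,
and so $Q\neq1$.

Suppose that $\deg Q\leqslant N/2r^2$. Then every $P_i$ is prime to $Q$. For
fixed $P_1,\ldots,P_r$, the cofactor $v$ runs over all monic polynomials of some
degree at least $\deg Q$, by~\eqref{eq:degrees}. So $x$ is equidistributed
modulo $Q$, the main term of~\eqref{eq:main} vanishes, and (i) holds.

Suppose finally that $\deg Q>N/2r^2$. The usual bound for Ramanujan sums gives
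$|\gamma_Q(x)|\leqslant|\gcd(x,Q)|/\varphi(Q)$, where $\varphi$ is Euler's
function. The average of $|\gcd(x,Q)|$ over all monic $x$ of degree $N$ is at
most the number $\tau(Q)$ of monic divisors of $Q$. So the main term is at most
$\tau(Q)/\varphi(Q)\ll|Q|^{-9/10}$, and (ii) holds.
\end{proof}

\subsection{The mean of a weight on a progression}

If $u\in A$ is nonzero and $\deg u\leqslant d$, then $u^pV_{m'}$ is a subgroup
of $V_m$. We show that each weight has mean close to $1$ on each of its cosets.

\begin{proposition}\label{prop:cosets}
For all $\delta\in\cD$, all $f\in I$, and all nonzero $u$ of degree at most $d$,
\[
  \E_{g\in u^pV_{m'}}w_\delta(f+g)=1+O\bigl(q^{3pd-n/4r^2}\bigr).
\]
\end{proposition}

\begin{proof}
Let $\Lambda=X_\delta(u^pV_{m'})=u^pX_\delta(V_{m'})$, and let $\Lambda^\perp$
be the group of characters of $V_M$ that are trivial on $\Lambda$. With
$x_0=X_\delta(f)$, orthogonality gives
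\[
  \E_{g\in u^pV_{m'}}w_\delta(f+g)=\sigma^{-1}\sum_{\psi\in\Lambda^\perp}S(\psi).
\]
If $g\neq0$ and $X_\delta(g)=0$, then comparing leading terms shows that
$\deg g\equiv d\bmod p$. So the kernel of $X_\delta$ on $V_{m'}$ has dimension
at most $m'/p+1$, and
\begin{equation}\label{eq:index}
  |\Lambda^\perp|\leqslant q^{M-m'+m'/p+1}\leqslant q^{m/p+(p+3)d}.
\end{equation}
Apply Lemma~\ref{lem:expsum}. The trivial character gives the main term $1$.
By~\eqref{eq:eta}, \eqref{eq:sizes} and~\eqref{eq:index}, the terms
$O(\mathcal E)$ add up to
\[
  \ll q^{-\eta n+3n/r^2+(p+3)d}\leqslant q^{(p+3)d-5n/r^2}.
\]

It remains to sum $|Q|^{-9/10}$ over those $\psi\in\Lambda^\perp$ that fall
under case (ii) of the lemma. Since $p\geqslant5$ and $m>n/2$, the characters
with $\deg Q>m'/2$ contribute at most
\[
  |\Lambda^\perp|\,q^{-9m'/20}\leqslant q^{-m/4+(2p+5)d}\leqslant q^{3pd-n/8}.
\]

Now fix $i\leqslant m'/2$, and let us count the characters with $\deg Q=i$. The
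class of $X_\delta(g)$ modulo $Q$ depends only on $g$ modulo $Q^2$, and $V_{m'}$
meets every class modulo $Q^2$. So $y\mapsto\ee(ay/Q)$ is trivial on all of
$u^pX_\delta(A)$. Because $(n-d)X_\delta(\delta g)=\delta^2g'$, we deduce that
\[
  \ee(\alpha g')=1\quad\text{for all }g\in A,
\]
where $\alpha$ is the fractional part of $au^p\delta^2/Q$. Taking $g$ to be a
monomial, we see that $t^{-k}$ can occur in $\alpha$ only when $p\mid k$. So
$\alpha$ is a rational function with zero derivative, and hence a $p$-th power.
Its denominator divides $Q$. Thus $\alpha=(a_1/Q_1)^p$ with
$\deg a_1<\deg Q_1\leqslant i/p$, and there are $O(q^{2i/p})$ possibilities for
$\alpha$.

Each $\alpha$ arises from at most $|u^p\delta^2|\leqslant q^{(p+2)d}$ classes
$a/Q$ modulo $A$, and this class determines $\psi$. So the remaining
contribution is
\[
  \ll q^{(p+2)d}\sum_{i>N/2r^2}q^{(2/5-9/10)i}\ll q^{(p+2)d-n/4r^2}.
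\]
All three error terms are $O(q^{3pd-n/4r^2})$.
\end{proof}

\section{Averaging over directions}\label{sec:directions}

The Fourier transform of $w_\delta$ is supported on the characters that are
trivial on $H_\delta$. In this section we show that these supports rarely
overlap, except at characters that are controlled by
Proposition~\ref{prop:cosets}. For an additive character $\psi$ of $V_m$, let
$\pi(\psi)$ be the proportion of $\delta\in\cD$ such that $\psi$ is trivial on
$H_\delta$. Put $\rho=\lfloor d/p\rfloor-1$.

\begin{lemma}\label{lem:major}
If $\pi(\psi)\geqslant q^{-\rho}$, then $\psi$ is trivial on $u^pV_{m'}$ for
some nonzero $u$ of degree at most $d$. There are at most $q^{(p+3)d+1}$ such
characters $\psi$.
\end{lemma}

\begin{proof}
Consider the subgroup
\[
  \Delta=\{g\in V_d:\psi(gs^p)=1\text{ for all }s\in V_\ell\}.
\]
The directions counted by $\pi(\psi)$ form a coset of $\Delta$, so the index of
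$\Delta$ in $V_d$ is at most $q^\rho$. For $0\leqslant i<p$, the polynomials
$t^iy^p$ with $y\in V_{\rho+1}$ form a subgroup of $V_d$ of order $q^{\rho+1}$.
Hence $t^iu_i^p\in\Delta$ for some nonzero $u_i$ of degree at most $\rho$.

Let $u=u_0\cdots u_{p-1}$, which has degree at most $d$. If $s\in V_{\ell-d}$,
then $su/u_i\in V_\ell$, and therefore $\psi(t^iu^ps^p)=1$. The sums
$\sum_{i<p}t^is_i^p$ with $s_i\in V_{\ell-d}$ make up the group $V_{p(\ell-d)}$.
This group contains $V_{m'}$, since $d\geqslant p$. So $\psi$ is trivial on
$u^pV_{m'}$.

For the last assertion, there are fewer than $q^{d+1}$ choices of $u$, and
$u^pV_{m'}$ has index $q^{(p+2)d}$ in $V_m$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~E$'$, property (i)}]
For a character $\psi$ of $V_m$, put
\[
  W_\delta(\psi)=\E_{g\in V_m}\bigl(w_\delta(f_0+g)-1\bigr)\psi(g).
\]
By Parseval's identity, the quantity to be bounded is
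$\sum_\psi|\E_\delta W_\delta(\psi)|^2$.

We have $W_\delta(\psi)=0$ unless $\psi$ is trivial on $H_\delta$. So the
Cauchy--Schwarz inequality gives
$|\E_\delta W_\delta(\psi)|^2\leqslant\pi(\psi)\E_\delta|W_\delta(\psi)|^2$.
The characters with $\pi(\psi)<q^{-\rho}$ therefore contribute at most
\[
  q^{-\rho}\,\E_\delta\ \E_{f\in I}|w_\delta(f)-1|^2\ll q^{-d/p}
  \leqslant q^{-n/32p^2r^2}.
\]

Every other character is constant on the cosets of some subgroup $u^pV_{m'}$, by
Lemma~\ref{lem:major}. For such a character, Proposition~\ref{prop:cosets} gives
$W_\delta(\psi)\ll q^{3pd-n/4r^2}$ for every $\delta$. Since
$d\leqslant n/(32pr^2)+2$, these characters contribute
\[
  \ll q^{(p+3)d}\,q^{6pd-n/2r^2}\leqslant q^{8pd-n/2r^2}\ll q^{-n/4r^2}.
\]
This proves (i) with $b=1/(32p^2r^2)$. The proof of
Theorem~\ref{thm:decomposition} is complete.
\end{proof}

\section{Disjointness and uniformity}\label{sec:applications}

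In this section we deduce the other results of Section~\ref{sec:results}. We may
assume that $n$ is large. By Theorem~\ref{thm:decomposition}, on $I$ we have
\begin{equation}\label{eq:split}
  \mu=\E_\delta\mu w_\delta+\mu_0,\qquad
  |\mu_0|\leqslant C_0+1,\qquad
  \E_{f\in I}|\mu_0(f)|^2\ll q^{-bn}.
\end{equation}

\subsection{Deterministic sequences}

For a single function $\mu w_\delta$, the argument is the moment method by which
Chowla's conjecture implies Sarnak's~\cite{Sarnak,Tao}.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:patterns}}]
We take $C\geqslant1$, and so may assume that $k\leqslant|V|$. For
$F\colon I\to\C$ put
\[
  \|F\|_{\cA}=\E_{f\in I}\ \max_{a\in\cA}\ \Bigl|\E_{h\in V}F(f+h)a(h)\Bigr|.
\]
This is a seminorm, and it is at most the mean of $|F|$ on $I$.
By~\eqref{eq:split},
\[
  \|\mu\|_{\cA}\leqslant\max_\delta\|\mu w_\delta\|_{\cA}+O(q^{-bn/2}).
\]
Let $F=\mu w_\delta$. H\"older's inequality gives
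\[
  \|F\|_{\cA}^{2k}\leqslant
  \sum_{a\in\cA}\ \E_{f\in I}\ \Bigl|\E_{h\in V}F(f+h)a(h)\Bigr|^{2k}
  \leqslant|\cA|\E_{\mathbf h\in V^{2k}}\
  \Bigl|\E_{f\in I}\ \prod_{i=1}^{2k}F(f+h_i)\Bigr|.
\]
If some entry of $\mathbf h$ occurs exactly once, then the inner average is
$O_k(q^{-b_{2k}n})$ by Theorem~\ref{thm:decomposition}(ii). Otherwise
$\mathbf h$ has at most $k$ distinct entries. The number of such $\mathbf h$ is
at most $\binom{|V|}{k}k^{2k}\leqslant(3k|V|)^k$. Hence
\[
  \|F\|_{\cA}^{2k}\leqslant
  |\cA|\Bigl(C_0^{2k}(3k/|V|)^k+O_k(q^{-b_{2k}n})\Bigr),
\]
and~\eqref{eq:patterns} follows on taking $2k$-th roots.
\end{proof}

Take $k=\lfloor\log|\cA|\rfloor+1$ in Theorem~\ref{thm:patterns}, so that
$|\cA|^{1/2k}\leqslant2$. If $|\cA|$ stays bounded as $n\to\infty$, we obtain
\begin{equation}\label{eq:entropy}
  \|\mu\|_{\cA}\leqslant2C\sqrt{\frac{1+\log|\cA|}{|V|}}+o(1),
\end{equation}
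uniformly in $I$, $V$ and $\cA$.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:sarnak}}]
We may assume that $|a|\leqslant1$. Let $\varepsilon>0$. Since $a$ is
deterministic, there are an integer $L$ and a set $\cA$ of patterns of $a$ on
$V_L$, with $1+\log|\cA|\leqslant\varepsilon^2q^L$, such that every pattern of
$a$ on $V_L$ is within $\varepsilon$ of a member of $\cA$. Once $m\geqslant L$,
the interval $I$ is invariant under $V_L$, and so
\[
  \Bigl|\E_{f\in I}\mu(f)a(f)\Bigr|
  =\Bigl|\E_{f\in I}\ \E_{h\in V_L}\mu(f+h)a(f+h)\Bigr|
  \leqslant\varepsilon+\|\mu\|_{\cA}.
\]
By~\eqref{eq:entropy} this is at most $(2C+1)\varepsilon+o(1)$, uniformly in
$I$. As $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{cor:complexity}}]
For (i), assume again that $|a|\leqslant1$. Take $k=\lceil2\kappa\rceil$ and
$L=\lfloor\min(c_k,\theta)n\rfloor$, with $c_k$ as in
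Theorem~\ref{thm:patterns}. Let $\cA$ be the set of all patterns of $a$ on
$V_L$. Then $|\cA|^{1/2k}\ll_aq^{L/4}$, and
\[
  \Bigl|\E_{f\in I}\mu(f)a(f)\Bigr|\leqslant\|\mu\|_{\cA}
  \ll_aq^{L/4}\bigl(q^{-L/2}+q^{-c_kn}\bigr)\ll q^{-L/4}.
\]

For (ii), let $\cA$ be the set of vectors in question, so that
$|\cA|\leqslant3^{|V|}$. Choosing for each $f$ its own vector shows that
$\|\mu\|_{\cA}\geqslant\E_{f\in I}\mu(f)^2$. The number of $f\in I$ that are not
squarefree is at most
\[
  \sum_{\deg P\leqslant n/2}\Bigl(\frac{q^m}{|P|^2}+1\Bigr)
  \leqslant\frac{q^m}{q-1}+O(q^{n/2}).
\]
Since $q\geqslant5$ and $\theta>1/2$, we get $\|\mu\|_{\cA}\geqslant3/4-o(1)$.
For large $n$, the bound~\eqref{eq:entropy} now gives
$1+\log|\cA|\geqslant|V|/(16C^2)$.
\end{proof}

\subsection{Gowers norms}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:gowers}}]
The quantity $\|F\|_{U^k(I;V)}$ is the $L^{2^k}$ mean, over $f\in I$, of the
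usual $U^k$ norm of $F(f+\cdot)$ on the group $V$. By the standard properties of
that norm~\cite[Section 11.1]{TV}, it is a seminorm and is at most the $L^{2^k}$
mean of $F$ on $I$. So~\eqref{eq:split} gives
\[
  \|\mu\|_{U^k(I;V)}\leqslant\max_\delta\|\mu w_\delta\|_{U^k(I;V)}
  +O_k\bigl(q^{-bn/2^k}\bigr).
\]
For all but a proportion $2^k/|V|$ of the tuples $\mathbf h\in V^k$, we have
$\omega\cdot\mathbf h\neq0$ for every $\omega\neq0$. For these tuples the shift
$0$ occurs exactly once among the $2^k$ shifts $\omega\cdot\mathbf h$, and
Theorem~\ref{thm:decomposition}(ii) applies with $j=2^k$. Hence
\[
  \|\mu w_\delta\|_{U^k(I;V)}^{2^k}\ll_k|V|^{-1}+q^{-b_{2^k}n},
\]
which proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKLR} E.~H. El Abdalaoui, J. Ku{\l}aga-Przymus, M. Lema\'nczyk and
T. de la Rue, \emph{The Chowla and the Sarnak conjectures from ergodic theory
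point of view}, Discrete Contin. Dyn. Syst. \textbf{37} (2017).

\bibitem{BL} P.-Y. Bienvenu and T.~H. L\^e, \emph{Linear and quadratic
uniformity of the M\"obius function over $\F_q[t]$}, Mathematika \textbf{65}
(2019).

\bibitem{CR} D. Carmon and Z. Rudnick, \emph{The autocorrelation of the M\"obius
function and Chowla's conjecture for the rational function field}, Q. J. Math.
\textbf{65} (2014).

\bibitem{CCG} B. Conrad, K. Conrad and R. Gross, \emph{Prime specialization in
genus $0$}, Trans. Amer. Math. Soc. \textbf{360} (2008).

\bibitem{FKM} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{An inverse theorem
for Gowers norms of trace functions over $\F_p$}, Math. Proc. Cambridge Philos.
Soc. \textbf{155} (2013).

\bibitem{GR} S.~W. Graham and C.~J. Ringrose, \emph{Lower bounds for least
quadratic non-residues}, in: Analytic Number Theory, Progr. Math. \textbf{85},
Birkh\"auser, 1990.

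\bibitem{Hayes} D.~R. Hayes, \emph{The distribution of irreducibles in
$\mathrm{GF}[q,x]$}, Trans. Amer. Math. Soc. \textbf{117} (1965).

\bibitem{Hayes3} D.~R. Hayes, \emph{The expression of a polynomial as a sum of
three irreducibles}, Acta Arith. \textbf{11} (1966).

\bibitem{HB} D.~R. Heath-Brown, \emph{Hybrid bounds for Dirichlet
$L$-functions}, Invent. Math. \textbf{47} (1978).

\bibitem{HBcubic} D.~R. Heath-Brown, \emph{The largest prime factor of $X^3+2$},
Proc. London Math. Soc. \textbf{82} (2001).

\bibitem{KMT} O. Klurman, A.~P. Mangerel and J. Ter\"av\"ainen,
\emph{Correlations of multiplicative functions in function fields}, Mathematika
\textbf{69} (2023).

\bibitem{LN} R. Lidl and H. Niederreiter, \emph{Finite Fields}, second edition,
Cambridge University Press, 1997.

\bibitem{MRTTZ} K. Matom\"aki, M. Radziwi{\l}{\l}, T. Tao, J. Ter\"av\"ainen and
T. Ziegler, \emph{Higher uniformity of bounded multiplicative functions in short
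intervals on average}, Ann. of Math. \textbf{197} (2023).

\bibitem{MSTT} K. Matom\"aki, X. Shao, T. Tao and J. Ter\"av\"ainen,
\emph{Higher uniformity of arithmetic functions in short intervals I. All
intervals}, Forum Math. Pi \textbf{11} (2023).

\bibitem{MR} L. Mili\'cevi\'c and \v Z. Randelovi\'c, \emph{M\"obius function is
strongly orthogonal to polynomial phases over $\F_p[t]$}, preprint, 2025.

\bibitem{Porritt} S. Porritt, \emph{A note on exponential-M\"obius sums over
$\F_q[t]$}, Finite Fields Appl. \textbf{51} (2018).

\bibitem{Rhin} G. Rhin, \emph{R\'epartition modulo $1$ dans un corps de s\'eries
formelles sur un corps fini}, Dissertationes Math. \textbf{95} (1972).

\bibitem{Rosen} M. Rosen, \emph{Number Theory in Function Fields}, Graduate
Texts in Mathematics \textbf{210}, Springer, 2002.

\bibitem{Sarnak} P. Sarnak, \emph{Three lectures on the M\"obius function,
randomness and dynamics}, lecture notes, Institute for Advanced Study, 2011.

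\bibitem{Sawin} W. Sawin, \emph{Square-root cancellation for sums of
factorization functions over short intervals in function fields}, Duke Math. J.
\textbf{170} (2021).

\bibitem{SS} W. Sawin and M. Shusterman, \emph{On the Chowla and twin primes
conjectures over $\F_q[T]$}, Ann. of Math. \textbf{196} (2022);
arXiv:1808.04001.

\bibitem{Tao} T. Tao, \emph{The Chowla conjecture and the Sarnak conjecture},
What's new (weblog), 2012.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge
University Press, 2006.

\end{thebibliography}

\end{document}
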